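\documentclass[onecolumn,11pt,aps,nofootinbib,tightenlines]{revtex4}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Norm}[2]{\left\|#1\right\|_{#2}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
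\title{Rapid convergence from the spectral gap alone:\\ classical and quantum Markov processes in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in two dimensions a spectral gap implies rapid mixing. For the Glauber dynamics of any system of $N$ discrete spins in the plane with bounded interactions of finite range, a lower bound on the gap yields a logarithmic Sobolev inequality with a constant independent of $N$. The mixing time is then $O(\log N)$, where the usual spectral estimate gives $O(N)$. The gap is assumed for one Gibbs measure only, and we require neither translation invariance, nor monotonicity, nor any control of other boundary conditions. On the infinite lattice, a gap for one Gibbs measure forces uniqueness and strong spatial mixing. In particular, whenever a planar model has coexisting phases, all of them are gapless. The central tool is a test function that spreads the boundary of a droplet over many length scales. Finally, we deduce that a gap implies rapid mixing for the Davies semigroups of planar stabilizer Hamiltonians and of planar commuting two-body Hamiltonians.
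\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Markov chain that samples a thermal state is useful, as an algorithm or as a model of relaxation, only if one knows how long it has to run. Usually the most accessible information is its second eigenvalue. Szehr, Reeb and Wolf \cite{SRW} asked what the eigenvalues of a transition map $\cT$ can guarantee, in the form of estimates
\begin{align}
\Norm{\cT^t-\cT_\infty}{1\to1}\leq K\mu^t .\label{form}
\end{align}
Here $\cT_\infty$ projects onto the stationary state and $\mu$ is the largest modulus of the remaining eigenvalues. They proved such estimates for arbitrary classical and quantum chains, and they showed that in this generality $K$ must grow exponentially with the number of states. For Gibbs samplers of $N$ spins that satisfy detailed balance they obtained $K=e^{O(N)}$. If $\mu$ stays away from $1$, this gives convergence in time $O(N)$. In the familiar examples, however, the convergence is \emph{rapid}: $K$ is a polynomial in $N$, and the time is $O(\log N)$. We ask whether this can be inferred from $\mu$.

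The established routes to rapid mixing need more than a single gap. In one dimension no hypothesis is required at all \cite{HS89,Zeg}. In higher dimensions one proves a logarithmic Sobolev inequality. The theorems of Stroock and Zegarlinski \cite{SZ}, Lu and Yau \cite{LY} and Martinelli and Olivieri \cite{MO} provide this inequality if the gap is bounded below \emph{uniformly over all boxes and all boundary conditions}, see also \cite{Mar,Cesi}. This is an assumption on exponentially many other chains. In the plane it can be replaced by the exponential decay of the influence of arbitrary boundary conditions \cite{MOS}, which is again a worst-case assumption. Recent work derives gap estimates from weaker static conditions \cite{YK,BGPZ}. Rapid mixing has also been proved for quantum spin chains by using more of the spectrum than the gap \cite{CD}.

There is a physical reason why one gap might not suffice. The gap is a statement in $\ell^2$ of the stationary measure, whereas mixing concerns the worst initial state. A large droplet of a competing phase has a tiny stationary weight and takes a long time to disappear. Huse and Fisher \cite{HF} argued that in two dimensions such droplets nevertheless close the gap. For the Ising model this was proved by Bodineau and Martinelli \cite{BM}, whose argument uses the known order parameter and the Wulff construction. For a general interaction there is no list of phases to start from, and the obstruction to mixing need not be a bulk phase.

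We show that in two dimensions \emph{every} obstruction to rapid mixing is visible in the gap. For all planar spin systems with bounded local interactions, Inequality~\eqref{form} holds with $K$ polynomial in $N$, with constants that depend only on local parameters and on a lower bound for the gap. To our knowledge it was not known before that the gap of one planar Gibbs measure even implies its uniqueness.

Section~\ref{prel} fixes the setting. Section~\ref{classical} recalls two standard estimates. Section~\ref{main} contains the main result, its consequences and its proof, followed by a discussion of its limits. Section~\ref{quantum} treats quantum Markov processes.

\section{Preliminaries}\label{prel}

\subsection{Planar spin systems}

Distances in $\ZZ^2$ are measured in the maximum norm. For $A\subset\ZZ^2$ we write $A^k$ for the set of sites within distance $k$ of $A$, and we put $\partial A=A^1\setminus A$ and $B_r(x)=\{x\}^r$. Rectangles and segments are parallel to the axes, and their lengths are counted in sites. The inverse temperature is absorbed in the Hamiltonian.

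\begin{definition}[Planar spin system]\label{planar}
A planar spin system with parameters $(s,J,q)$ is a finite set $\Lambda$ of $N$ spins, each taking at most $s$ values, together with a Hamiltonian $H=\sum_{Z\subset\Lambda}h_Z$ such that
\begin{enumerate}
\item $h_Z$ depends only on the spins in $Z$, and $\sum_{Z\ni x}\Norm{h_Z}{\infty}\leq J$ for every $x$,
\item there is a map $\iota:\Lambda\to\ZZ^2$, at most $q$-to-one, for which $\iota(Z)$ has diameter at most $1$ whenever $h_Z\neq0$.
\end{enumerate}
\end{definition}

This covers interactions of range $r$ on an arbitrary finite subset of $\ZZ^2$ with any fixed boundary condition, by taking $\iota(x)=\lfloor x/r\rfloor$. It also covers the other periodic planar lattices, slabs of bounded thickness, and tori, which can be folded flat.

\subsection{Glauber dynamics}

Let $\pi\propto e^{-H}$ and let $E_x$ be the conditional expectation given all spins except the one at $x$. The heat-bath dynamics has the generator $\cL=\sum_x(E_x-1)$, so each spin is updated at rate one. We write $\cT^t$ for the action of $e^{t\cL}$ on probability vectors. The generator is self-adjoint on $\ell^2(\pi)$, with Dirichlet form
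\begin{align*}
\cE(f)=\sum_x\Norm{f-E_xf}{2}^2=\sum_x\pi(\Var_xf).
\end{align*}
Its spectral gap $\gamma\leq1$ is the best constant in the Poincar\'e inequality
\begin{align}
\gamma\Var_\pi f\leq\cE(f),\label{poincare}
\end{align}
and $\mu=e^{-\gamma}$. For $f\geq0$ let $\Ent_\pi f=\pi(f\log f)-\pi(f)\log\pi(f)$, and let $\Ent_x$ be the same functional for the conditional law of the spin at $x$. We say that the entropy \emph{tensorizes} with constant $C$ if
\begin{align}
\Ent_\pi f\leq C\sum_x\pi(\Ent_xf)\qquad\text{for all }f\geq0.\label{AT}
\end{align}
Linearizing \eqref{AT} gives \eqref{poincare} with $\gamma=1/C$. All single-site conditional probabilities are at least $e^{-2J}/s$, so $\Ent_x(f^2)$ is bounded by a constant times $\Var_xf$ \cite{DSC}. Hence \eqref{AT} also implies the logarithmic Sobolev inequality
\begin{align}
\Ent_\pi(f^2)\leq C'\,\cE(f).\label{LSI}
\end{align}
For a bounded number of spins, \eqref{AT} holds with a bounded constant, by comparison with the uniform product measure \cite{HS87}.

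\subsection{Gibbs measures on the lattice}\label{lattice}

A \emph{lattice potential} consists of a set $S_x$ with $1\leq|S_x|\leq s$ for each $x\in\ZZ^2$, and of terms $h_Z$ with $\operatorname{diam}Z\leq1$ and $\sum_{Z\ni x}\Norm{h_Z}{\infty}\leq J$. It need not be translation invariant. For finite $A$, let $\pi_A^\eta$ be the Gibbs distribution in $A$ with the configuration $\eta$ fixed outside, and put $E_Af(\eta)=\pi_A^\eta(f)$.

A probability measure $\nu$ is \emph{Gibbs in $A$} if $\nu(E_Af)=\nu(f)$ for all $f$. It is then Gibbs in every subset of $A$. If we condition on the spins in a finite set $I$, it remains Gibbs in $A\setminus I$. A \emph{Gibbs measure} is Gibbs in every finite set. It has a gap $\gamma$ if \eqref{poincare} holds for all $f$ that depend on finitely many spins. We write $\Norm{\nu-\nu'}{A}\in[0,1]$ for the total variation distance of the marginals on $A$.

Changing one spin on $\partial A$ changes all probabilities in $A$ by a factor of at most $e^{4J}$. We use this in two forms.
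\begin{enumerate}
\item[(F1)] If $g\geq0$ is a nonzero function of the spins in $A$, then $\log E_Ag$ depends only on the spins in $\partial A$, and each of them changes it by at most $4J$.
\item[(F2)] If $\nu$ and $\nu'$ are Gibbs in $A$, their marginals on $A$ satisfy $\nu\leq e^{4J|\partial A|}\nu'$.
\end{enumerate}

\section{Classical convergence estimates}\label{classical}

\subsection{Convergence from a logarithmic Sobolev inequality}

The first estimate is a form of the bound of Diaconis and Saloff-Coste \cite{DSC}. We do not assume that the semigroup is positive, because Section~\ref{quantum} needs this generality.

\begin{lemma}\label{nash}
Let $\pi$ be a probability vector with entries at least $e^{-a}$, where $a\geq1$. Let $L$ be self-adjoint on $\ell^2(\pi)$, let $e^{tL}$ be contractive on $\ell^1(\pi)$, and suppose that $\Ent_\pi(|f|^2)\leq C\langle f,-Lf\rangle$ for all $f$. Then, for $t_*=\frac C2\log a$,
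\begin{align*}
\Norm{e^{t_*L}}{1\to2}=\Norm{e^{t_*L}}{2\to\infty}\leq\sqrt e\qquad\text{and}\qquad\tr e^{2t_*L}\leq e .
\end{align*}
\end{lemma}
\begin{proof}
Let $\Norm{f}{1}=1$ and $u(t)=\log\Norm{e^{tL}f}{2}^2$, so that $u(0)\leq a$. Jensen's inequality gives $\Ent_\pi(|g|^2)\geq\Norm{g}{2}^2\log(\Norm{g}{2}^2/\Norm{g}{1}^2)$ for every $g$. Hence $u'\leq-2u/C$ and $u(t_*)\leq1$. The two operator norms agree by duality. The trace is the $\pi$-average over $\eta$ of $\Norm{e^{t_*L}(\one_\eta/\pi(\eta))}{2}^2$.
\end{proof}

\subsection{Decay of correlations from a gap}

Let $\pi$ be a Gibbs measure of a lattice potential with a gap $\gamma\in(0,1]$, and put $\kappa=\frac18\log(1+\gamma/64)$. Norms $\Norm{\cdot}{2}$ refer to $\pi$. The next lemma says that \emph{typical} boundary conditions have little influence. Its proof is that of the detectability lemma \cite{AALV,AAV}.

\begin{lemma}\label{detect}
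Let $A$ be finite and $k\geq0$.\\
i) If $g$ depends only on the spins in $A$, then $\Norm{E_{A^k}g-\pi(g)}{2}\leq2e^{-\kappa k}\Norm{g}{2}$.\\
ii) If $\nu$ is Gibbs in $A^k$ and its marginal on $A^{k+1}$ satisfies $\nu\leq e^m\pi$, then $\Norm{\nu-\pi}{A}\leq2e^{m/2-\kappa k}$.
\end{lemma}
\begin{proof}
i) Let $f_0=g-\pi(g)$. List the projections $E_x$, $x\in A^4$, as $P_1,\dots,P_n$, going through the four parity classes of $\ZZ^2$ one after the other. Put $f_j=P_jf_{j-1}$. Each class enlarges the set of relevant spins by at most one layer, so $f_n$ depends only on $A^4$.

Write $i\sim j$ if the two sites are at distance one. Otherwise $P_i$ and $P_j$ commute. Since $(1-P_i)f_i=0$, the triangle inequality gives
\begin{align*}
\Norm{(1-P_i)f_n}{2}\leq\sum_{j>i,\ j\sim i}\Norm{(1-P_j)f_{j-1}}{2}.
\end{align*}
Each site has eight neighbors, so
\begin{align*}
\gamma\Norm{f_n}{2}^2\leq\cE(f_n)\leq64\sum_j\Norm{(1-P_j)f_{j-1}}{2}^2=64\big(\Norm{f_0}{2}^2-\Norm{f_n}{2}^2\big).
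\end{align*}
Thus the squared norm drops by the factor $1+\gamma/64$. We repeat this $\lfloor k/4\rfloor$ times. All sites that are used lie in $A^k$, and $E_{A^k}E_x=E_{A^k}$ for these sites. This proves the claim.

ii) For $0\leq g\leq1$ we have $|\nu(g)-\pi(g)|=|\nu(E_{A^k}g-\pi(g))|\leq e^{m/2}\Norm{E_{A^k}g-\pi(g)}{2}$.
\end{proof}

By (F2), part ii) always applies with $m$ proportional to the perimeter of $A^k$. In the plane this is of the same order as $k$, but with a constant that is too large. The proof of the main result consists of winning this borderline competition.

\section{Main result: Gap and convergence}\label{main}

\subsection{Transport along a cut}

For a finite set $\Gamma$, let $W_\Gamma(\nu,\nu')$ be the smallest expected number of sites of $\Gamma$ at which a coupling of $\nu$ and $\nu'$ disagrees. Clearly $W_\Gamma(\nu,\nu')\leq|\Gamma|\Norm{\nu-\nu'}{\Gamma}$. Coupling the spins in a subset $I\subset\Gamma$ first gives
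\begin{align}
W_\Gamma(\nu,\nu')\leq W_I(\nu,\nu')+\max_{\xi,\xi'}W_{\Gamma\setminus I}\big(\nu(\cdot\,|\xi),\nu'(\cdot\,|\xi')\big),\label{glue}
\end{align}
where $\xi$ and $\xi'$ are configurations on $I$. The following lemma turns a cheap coupling on a cut into a pointwise bound behind the cut. It is in the spirit of the Wasserstein continuity of relative entropy \cite{PW}.

\begin{lemma}\label{ratio}
Let $A\subset A'$ be finite and $\Gamma\subset\partial A'$. Let $\nu$ and $\nu'$ be Gibbs in $A'$, and suppose that the spins in $\partial A'\setminus\Gamma$ have the same fixed values under both measures. Then every configuration $\xi$ on $A$ satisfies
\begin{align*}
\log\frac{\nu(\xi)}{\nu'(\xi)}\leq4J\,W_\Gamma\big(\nu(\cdot\,|\xi),\nu'\big).
\end{align*}
\end{lemma}
\begin{proof}
Let $\Phi=\log E_{A'}\one_\xi$, regarded as a function of the spins in $\Gamma$. On $\Gamma$, the measure $\nu(\cdot\,|\xi)$ has the density $e^\Phi/\nu(\xi)$ with respect to $\nu$. Relative entropy is nonnegative, so $\nu(\Phi\,|\xi)\geq\log\nu(\xi)$. Jensen's inequality gives $\nu'(\Phi)\leq\log\nu'(\xi)$. Subtract the two inequalities and use (F1).
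\end{proof}

\subsection{The convergence bound}

\begin{theorem}\label{finite}
For all $s,J,q$ and $\gamma_0>0$ there is a constant $C$ with the following property. If a planar spin system with parameters $(s,J,q)$ has a gap $\gamma\geq\gamma_0$, then its entropy tensorizes with constant $C$, and for all $t\geq0$
\begin{align*}
\Norm{\cT^t-\cT_\infty}{1\to1}\leq(CN)^C\mu^t,\qquad\mu=e^{-\gamma}.
\end{align*}
\end{theorem}

We obtain this from a statement about the infinite lattice.

\begin{theorem}\label{infinite}
Suppose that one Gibbs measure $\pi$ of a lattice potential has a gap $\gamma>0$. Then there is a constant $C=C(s,J,\gamma)$ such that\\
i) $\pi$ is the only Gibbs measure,\\
ii) for every rectangle $Q$ and every $\eta$, the entropy of $\pi_Q^\eta$ tensorizes with constant $C$,\\
iii) if $\eta$ and $\eta'$ differ only at a site $y\notin Q$, then $\Norm{\pi_Q^\eta-\pi_Q^{\eta'}}{A}\leq Ce^{-\operatorname{dist}(y,A)/C}$ for all $A\subset Q$.
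\end{theorem}

Property iii) is strong spatial mixing for rectangles. Some consequences can be read off directly.
\begin{enumerate}
\item A gap independent of $N$ gives a mixing time $O(\log N)$. In general this order cannot be improved \cite{HaS}. The same holds for Metropolis rates, and for all reversible single-spin rates that are bounded above and below, because their Dirichlet forms are comparable.
\item The second eigenvalue controls the whole low-lying spectrum. By Lemma~\ref{nash}, the operator $-\cL$ has at most $e(CN)^{C\lambda}$ eigenvalues in $[0,\lambda]$, and the normalized eigenvectors are bounded pointwise by the same quantity. This is the information that is needed to apply the $\ell^2$ bound in \cite[Sec.~V\,B]{SRW}.
\item One boundary condition controls all others. Consider a translation-invariant potential whose gaps stay bounded below along \emph{some} sequence of growing squares, with fixed, free or periodic boundary conditions. Center the squares at the origin and take a weak limit. The limit is a Gibbs measure, and it inherits \eqref{poincare} because both sides involve only local functions. So Theorem~\ref{infinite} applies.
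\item If a planar potential has more than one Gibbs measure, none of them has a gap. In the translation-invariant case, the gap then tends to zero along every sequence of growing squares, whatever the boundary conditions. This includes all first-order transitions and all symmetry-broken phases of discrete spins with bounded interactions of finite range.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{finite} from Theorem~\ref{infinite}]
Merge the spins in each fibre $\iota^{-1}(y)$ into one spin, and let $S_y$ be a single point if the fibre is empty. This defines a lattice potential with parameters $s^q$ and $qJ$. The mean conditional variance over a fibre is at least that over any of its spins, so the merged system has a gap of at least $\gamma_0/q$. Apply Theorem~\ref{infinite} ii) to a rectangle that contains $\iota(\Lambda)$, and then tensorize the entropy inside each fibre. This gives \eqref{AT}, and hence \eqref{LSI}.

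Every configuration has probability at least $e^{-N(2J+\log s)}$. So Lemma~\ref{nash} applies with $t_*\leq C\log(CN)$. If $f_t$ is the density of the chain at time $t\geq t_*$, then
\begin{align*}
\Norm{f_t-1}{1}\leq\Norm{f_t-1}{2}\leq\sqrt e\,e^{-\gamma(t-t_*)}.
\end{align*}
For $t<t_*$ the left side is at most $2$. Since $\gamma\leq1$, we can take $K=2e^{t_*}$ in \eqref{form}.
\end{proof}

The proof of Theorem~\ref{infinite} has three parts. We first show that boundary conditions cannot change spatial averages. We then show that a rectangle is screened from all boundary conditions by a thin collar. Finally, we cut rectangles and tensorize the entropy. Throughout, $\pi$ is the given Gibbs measure. We may assume $\gamma\leq1\leq J$. All constants may depend on $s$, $J$ and $\gamma$, and they are uniform in the position on the lattice.

\subsection{Boundary conditions do not change spatial averages}

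Suppose that some boundary condition creates a droplet of radius $R$ that looks different from $\pi$. By (F2), this droplet has $\pi$-probability at least $e^{-O(R)}$. The Poincar\'e inequality bounds the probability of a macroscopic deviation by $e^{-cR}$, which is no contradiction yet. We improve $c$ to an arbitrarily large constant. For this we measure the size of the droplet on $m$ length scales at once, in such a way that a given site is undecided on only about one of them. The idea of testing the gap with a droplet comes from \cite{HF,BM}. The test function below needs no knowledge of the phases.

\begin{proposition}\label{average}
For all $r\geq1$ and $\epsilon>0$ there is $R_0$ with the following property. Let $R\geq R_0$, let $\nu$ be Gibbs in $B_{2R}(z)$, and let $g_x$ be functions with values in $[0,1]$ that depend only on the spins in $B_r(x)$. Then
\begin{align*}
\sum_{x\in B_R(z)}|\nu(g_x)-\pi(g_x)|\leq\epsilon\,|B_R(z)|.
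\end{align*}
\end{proposition}
\begin{proof}
Fix an integer $M\geq16/\kappa$. Let $m\geq10$ be an integer, to be chosen at the end, and let $\tau_0\geq\max\{m,r,16J\}$ be an integer. Put $\tau_j=2^j\tau_0$. In this proof the constants $C_1,C_2,C_3$ do not depend on $m$, $r$ or $R$.

\emph{Step 1: a hierarchy of rare events.} Fix $x$ and omit it from the notation for now. For $0\leq j\leq m$ let $U_j=B_{M\tau_j}(x)$ and define recursively
\begin{align*}
u_0=|E_{U_0}g_x-\pi(g_x)|,\qquad\cB_j=\{u_j>e^{-\tau_j}\},\qquad u_j=E_{U_j}\one_{\cB_{j-1}}\quad(j\geq1).
\end{align*}
The function $u_j$ depends only on the spins in $\partial U_j$. We claim that
\begin{align}
\pi(\cB_j)\leq e^{-3\tau_j}.\label{rare}
\end{align}
For $j=0$, Lemma~\ref{detect} i) with $k=M\tau_0-r\geq M\tau_0/2$ gives $\Norm{u_0}{2}\leq2e^{-8\tau_0}$, and \eqref{rare} follows. For $j\geq1$, the same lemma with $k=M\tau_j/2-1\geq M\tau_j/4$ gives $\Norm{u_j-\pi(u_j)}{2}\leq2e^{-4\tau_j}$. By induction, $\pi(u_j)=\pi(\cB_{j-1})\leq e^{-3\tau_j/2}\leq\frac12e^{-\tau_j}$. Chebyshev's inequality now yields $\pi(\cB_j)\leq16e^{-6\tau_j}\leq e^{-3\tau_j}$.

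\emph{Step 2: about one scale is undecided.} For $1\leq j\leq m$, call the scale $j$ \emph{undecided} if $e^{-\tau_j}<u_j\leq e^{-\tau_j/4}$. Let $\Theta$ be the number of undecided scales, and put
\begin{align*}
\cN=\bigcup_{j=1}^m\big(\cB_{j-1}\cap\{u_j\leq e^{-\tau_j/4}\}\big).
\end{align*}
Let $\omega$ be \emph{any} measure that is Gibbs in $U_m$. Under $\omega$, the conditional probability of $\cB_{j-1}$ given the spins outside $U_j$ is $u_j$. Therefore
\begin{align}
\omega(\cN)\leq\sum_{j=1}^me^{-\tau_j/4}\leq me^{-m/2}\leq1/m.\label{except}
\end{align}
Outside $\cN$, the event $\cB_i$ implies $u_j>e^{-\tau_j/4}$ for all $j>i$, by induction on $j$. An undecided scale $i$ implies $\cB_i$. So $\Theta\leq1$ outside $\cN$, and
\begin{align}
\omega(\Theta)\leq1+m\,\omega(\cN)\leq2.\label{undecided}
\end{align}

\emph{Step 3: the test function.} Let $\phi$ be equal to $1$ on $[0,\frac12]$, equal to $0$ on $[\frac34,\infty]$, and linear in between. Restoring the index $x$, define
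\begin{align*}
G_{x,j}=\phi\Big(-\frac{\log u_{x,j}}{\tau_j}\Big),\qquad F=\frac1m\sum_{x\in B_R(z)}\sum_{j=1}^mG_{x,j}.
\end{align*}
We have $G_{x,j}\leq\one_{\cB_{x,j}}$. Outside $\cN_x$, the event $\cB_{x,0}$ implies $G_{x,j}=1$ for all $j$. Hence
\begin{align}
\pi(F)\leq e^{-3\tau_0}|B_R(z)|,\qquad\sum_{x\in B_R(z)}\one_{\cB_{x,0}}\leq F+\sum_{x\in B_R(z)}\one_{\cN_x}.\label{sandwich}
\end{align}

Let $\nabla_yF(\eta)$ be the largest absolute change of $F$ that results from changing the spin of $\eta$ at $y$. By (F1), such a change moves the argument of $\phi$ in $G_{x,j}$ by at most $4J/\tau_j\leq\frac14$. So it moves $G_{x,j}$ by at most $16J/\tau_j$. If it moves $G_{x,j}$ at all, then $y\in\partial U_{x,j}$, and the argument of $\phi$ at $\eta$ lies in $(\frac14,1)$. In that case the scale $j$ is undecided at $x$.

The set $\partial U_{x,j}$ has at most $16M\tau_j$ sites, and each $y$ lies in at most $16M\tau_j$ of the sets $\partial U_{x,j}$ with a given $j$. Here we use that the dimension is two: the factors $\tau_j$ cancel. With $C_1=256JM$ we get $\nabla_yF\leq C_1$ and $\sum_y\nabla_yF\leq\frac{C_1}{m}\sum_x\Theta_x$. Thus
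\begin{align}
\sum_y(\nabla_yF)^2\leq\frac{C_1^2}{m}\sum_{x\in B_R(z)}\Theta_x.\label{gradient}
\end{align}

\emph{Step 4: an exponential moment.} Put $C_2=36C_1^2$ and $\lambda_0=R^{-1}\sqrt{\gamma m/(2C_2)}$. For $0\leq\lambda\leq\lambda_0$ let $Z(\lambda)=\pi(e^{\lambda F})$ and $\pi_\lambda=e^{\lambda F}\pi/Z(\lambda)$. Take $R_0>M\tau_m$ so large that $\lambda_0C_1|U_m|\leq\log2$ for all $R\geq R_0$.

Given the spins outside $U_{x,m}$, the conditional law of $\pi_\lambda$ is then at most twice that of $\pi$. The latter is Gibbs in $U_{x,m}$, so \eqref{undecided} gives $\pi_\lambda(\Theta_x)\leq4$. Moreover, $\Var_y(e^{\lambda F/2})\leq\lambda^2(\nabla_yF)^2e^{\lambda F}$ pointwise, because $\lambda\nabla_yF\leq1$. We apply \eqref{poincare} to $e^{\lambda F/2}$ and use \eqref{gradient} together with $|B_R(z)|\leq9R^2$:
\begin{align*}
Z(\lambda)-Z(\lambda/2)^2\leq\frac{\lambda^2}{\gamma}\,\frac{C_2R^2}{m}\,Z(\lambda)=\frac{\lambda^2}{2\lambda_0^2}\,Z(\lambda).
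\end{align*}
Hence $\log Z(\lambda)\leq\lambda^2/\lambda_0^2+2\log Z(\lambda/2)$. Iterating this, as in \cite{GM,AS}, and using $2^i\log Z(2^{-i}\lambda_0)\to\lambda_0\pi(F)$, we obtain
\begin{align}
\log Z(\lambda_0)\leq2+\lambda_0\pi(F).\label{moment}
\end{align}

\emph{Step 5: conclusion.} The function $F$ depends only on the spins in $B_{2R}(z)$. Jensen's inequality, (F2) and \eqref{moment} give
\begin{align*}
\lambda_0\nu(F)\leq\log\nu(e^{\lambda_0F})\leq4J|\partial B_{2R}(z)|+2+\lambda_0\pi(F).
\end{align*}
Therefore $\nu(F)\leq\pi(F)+C_3|B_R(z)|/\sqrt m$. Since $\nu$ is Gibbs in each $U_{x,0}$, we have
\begin{align*}
|\nu(g_x)-\pi(g_x)|\leq\nu(u_{x,0})\leq e^{-\tau_0}+\nu(\cB_{x,0}).
\end{align*}
By \eqref{except} and \eqref{sandwich}, the average of the left side over $x$ is at most $e^{-m}+e^{-3m}+1/m+C_3/\sqrt m$. This is less than $\epsilon$ for large $m$.
\end{proof}

\subsection{Screening by a thin collar}

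Proposition~\ref{average} still allows a defect of small volume, such as a line, to carry information from the boundary to the center. We exclude this next. Let $b(n)$ be the least integer $k\geq1$ such that
\begin{align*}
\Norm{\nu-\pi}{A}\leq1/n
\end{align*}
for every rectangle $A$ with sides at most $n$ and every $\nu$ that is Gibbs in $A^k$. The function $b$ is non-decreasing.

\begin{proposition}\label{sublinear}
$b(n)=o(n)$.
\end{proposition}
\begin{proof}
We surround $A$ by a contour on which every boundary condition can be coupled cheaply to $\pi$. Then we apply Lemmas~\ref{ratio} and~\ref{detect}.

\emph{Step 1: short segments.} Fix an integer $M'\geq2$ with $\kappa(M'-1)\geq1+3\log s$. For a segment $I$ of $2r+1$ sites with center $x$, where $r\geq1$, put
\begin{align*}
U_I=B_{M'r}(x),\qquad g_I(\eta)=\Norm{\pi^\eta_{U_I}-\pi}{I}.
\end{align*}
Apply Lemma~\ref{detect} i) to the indicator of each configuration on $I$. This gives
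\begin{align}
\pi(g_I)\leq s^{2r+1}e^{-\kappa(M'-1)r}\leq e^{-r}.\label{segment}
\end{align}

Let $I_1,\dots,I_p$ be such segments inside a finite set $\Gamma$, and suppose that $U_{I_i}$ is disjoint from $I_1,\dots,I_{i-1}$ for each $i$. If $\nu'$ is Gibbs in all $U_{I_i}$, then
\begin{align}
W_\Gamma(\nu',\pi)\leq\Big|\Gamma\setminus\bigcup_iI_i\Big|+\sum_i|I_i|\big(\nu'(g_{I_i})+\pi(g_{I_i})\big).\label{cover}
\end{align}
To see this, couple the spins on $I_1,I_2,\dots$ in turn, each time optimally given the past, as in Marton's coupling \cite{Marton}. Under either measure, the law on $I_i$ given the earlier segments is an average of the measures $\pi^\eta_{U_{I_i}}$. Its distance from the marginal of $\pi$ is therefore at most the conditional expectation of $g_{I_i}$.

\emph{Step 2: covering a contour.} Let $\epsilon>0$. Choose $\ell_0\geq8M'$ and $t$ such that
\begin{align*}
e^{-\lfloor\ell_0/4M'\rfloor}\leq\epsilon,\qquad\Big(1-\frac1{4M'}\Big)^t\leq\epsilon,
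\end{align*}
and put $\ell_1=4^t\ell_0$. Let $\Gamma$ be the boundary of a rectangle whose sides are at least $\ell_1$. Remove the four corners of $\Gamma$ and divide the rest into straight pieces with lengths in $[\ell_1,2\ell_1)$.

From a piece of length $\ell$, select the segment $I$ that is centered at a middle site and has $r=\lfloor\ell/4M'\rfloor$. It covers at least the fraction $1/4M'$ of the piece, and it leaves two pieces of length at least $\ell/4$. The square $U_I$ has radius at most $\ell/4$, so it meets $\Gamma$ only inside the piece. Repeat the selection on the remaining pieces, for $t$ generations in total.

Ordered by generation, the selected segments $I_i$ satisfy the condition for \eqref{cover}. They leave at most $4+\epsilon|\Gamma|$ sites uncovered. By \eqref{segment}, each of their translates $I$ has $\pi(g_I)\leq\epsilon$, and $g_I$ depends only on spins within distance $\ell_1$ of the center of $I$.

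\emph{Step 3: averaging over contours.} Fix $\delta\in(0,1)$ and put $k=\lceil\delta n\rceil$. Let $A$ be a rectangle with sides at most $n$, and let $\nu$ be Gibbs in $A^{8k}$. Fix a configuration $\xi$ on $A^{k+1}$ and put $\nu'=\nu(\cdot\,|\xi)$. For large $n$ we can cover $\Gamma=\partial A^{5k}$ as in Step~2. Note that $|\Gamma|\leq48n$.

For each $x\in\Gamma$, the measure $\nu'$ is Gibbs in $B_{2k}(x)$. Apply Proposition~\ref{average} with $R=k$ and $r=\ell_1$ around the center of $I_i$. For large $n$, it shows that the average of $\nu'(g_{I_i+z})$ over $z\in B_k(0)$ is at most $2\epsilon$. By \eqref{cover}, there is thus a $z\in B_k(0)$ with
\begin{align*}
W_{\Gamma+z}(\nu',\pi)\leq4+4\epsilon|\Gamma|.
\end{align*}
We have $A^{k+1}\subset A^{5k}+z\subset A^{8k}$. So Lemma~\ref{ratio} gives $\log(\nu(\xi)/\pi(\xi))\leq4J(4+192\epsilon n)$. If $\epsilon$ was chosen small enough in terms of $\delta$, this is at most $\kappa k$ for large $n$, uniformly in $\xi$. Lemma~\ref{detect} ii) then yields $\Norm{\nu-\pi}{A}\leq2e^{-\kappa k/2}\leq1/n$. Hence $b(n)\leq8\lceil\delta n\rceil$ for all large $n$.
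\end{proof}

This estimate improves itself, because thinner collars give cheaper couplings and cheaper couplings give thinner collars. For a segment $\Gamma$, let $\Gamma^{[k]}$ be the rectangle that is obtained by thickening $\Gamma$ by $k$ sites on each side, in the transverse direction only. Define
\begin{align*}
w(n,k)=\sup W_\Gamma(\nu,\nu'),
\end{align*}
where $\Gamma$ ranges over the segments of at most $n$ sites, and $\nu,\nu'$ over the measures that are Gibbs in $\Gamma^{[k]}$. No assumption is made on the spins beyond the ends of $\Gamma$.

\begin{proposition}\label{thin}
For large $n$ we have $b(n)\leq n^{2/5}$, and $w(n,\lceil n^{2/5}\rceil)=o(\log n)$.
\end{proposition}
\begin{proof}
Clearly $w(n,k)\leq n$, and $w$ is non-decreasing in $n$. If two segments on the same line are disjoint, then conditioning on one of them preserves the Gibbs property in the thickening of the other. So \eqref{glue} gives
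\begin{align}
w(n+n',k)\leq w(n,k)+w(n',k).\label{subadd}
\end{align}
Suppose that $b(n)\leq k$, and let $I$ be $\Gamma$ with $b(n)$ sites removed at each end. Then $I^{b(n)}\subset\Gamma^{[k]}$, so $W_I(\nu,\nu')\leq n\cdot2/n=2$. We couple $I$ first, if it is not empty, and then the two ends. This gives
\begin{align}
w(n,k)+2\leq2\big(w(b(n),k)+2\big)\qquad\text{if }b(n)\leq k.\label{cantor}
\end{align}
For any $\delta>0$, Proposition~\ref{sublinear} shows that $b(\ell)\leq\delta\ell$ for all $\ell$ above some threshold. Starting from $\ell=k$, we reach this threshold after at most $1+\log k/\log(1/\delta)$ applications of \eqref{cantor}. Since $\delta$ is arbitrary,
\begin{align}
w(k,k)\leq k^{o(1)}.\label{subpoly}
\end{align}

Now assume that $b(n)\leq n^a$ for large $n$, where $0<a\leq1$, and let $\frac a{1+a}<a'<a$. We show that $b(n)\leq n^{a'}$ for large $n$. Put $k=\lfloor n^{a'}/5\rfloor$ and $\ell=\lfloor k^{1/a}\rfloor$. Then $b(\ell)\leq k$, so \eqref{cantor} and \eqref{subpoly} give $w(\ell,k)\leq n^{o(1)}$. By \eqref{subadd},
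\begin{align*}
w(7n,k)\leq n^{1-a'/a+o(1)}=o(k).
\end{align*}
Let $A$ be a rectangle with sides at most $n$, let $\nu$ be Gibbs in $A^{5k}$, and let $\xi$ be a configuration on $A^{k+1}$. Without its corners, $\partial A^{3k}$ consists of four segments of at most $7n$ sites. The thickening of each of them lies in $A^{5k}\setminus A^{k+1}$ and misses the other three. Therefore
\begin{align*}
W_{\partial A^{3k}}\big(\nu(\cdot\,|\xi),\pi\big)\leq4+4w(7n,k)=o(k).
\end{align*}
Lemmas~\ref{ratio} and~\ref{detect} ii) give $\Norm{\nu-\pi}{A}\leq2e^{o(k)-\kappa k}\leq1/n$. Thus $b(n)\leq5k\leq n^{a'}$.

We may start with $a=1$. Two applications lead to $a=\frac35$ and then to $a=\frac25$. Finally, we iterate \eqref{cantor} with $k=\lceil n^{2/5}\rceil$. The length becomes bounded after $\log\log n/\log\frac52+O(1)$ steps. Hence $w(n,k)=O((\log n)^\theta)$ with $\theta=\log2/\log\frac52<1$.
\end{proof}

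\subsection{Cutting rectangles}

We have shown that a full column of a rectangle can be coupled at a cost $o(\log n)$, even where it touches the boundary. It follows that the boundary cannot transmit information either. That a one-dimensional boundary should be unable to do so is the idea behind \cite{MOS}.

\begin{proposition}\label{cut}
Let $n$ be large, let $Q$ be a rectangle with sides at most $n$, and let $\eta$ be arbitrary. Consider a strip of $\lceil n^{2/3}\rceil$ consecutive columns of $Q$. Under $\pi_Q^\eta$, the joint law of the configurations to the left and to the right of the strip has a density in $[1-\frac1n,1+\frac1n]$ with respect to the product of their laws. The same holds for rows.
\end{proposition}
\begin{proof}
Put $k=\lceil n^{2/5}\rceil$ and $t=\lceil n^{1/5}\rceil$. The strip contains columns $\Gamma_0,\dots,\Gamma_t$ with spacing $2k+2$. The interactions have range one, so the configurations on these columns form a Markov chain. Let $p_i(\zeta,\xi)$ be its transition probability from $\Gamma_{i-1}$ to $\Gamma_i$.

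Let $\Gamma$ be the column halfway between $\Gamma_{i-1}$ and $\Gamma_i$. We apply Lemma~\ref{ratio} with $A=\Gamma_i$, with $A'$ the part of $Q$ to the right of $\Gamma$, and with $\nu=\pi_Q^\eta(\cdot\,|\zeta)$ and $\nu'=\pi_Q^\eta(\cdot\,|\zeta')$. Both $\nu(\cdot\,|\xi)$ and $\nu'$ are Gibbs in $\Gamma^{[k]}$. By Proposition~\ref{thin},
\begin{align*}
p_i(\zeta,\xi)\leq e^{4Jw(n,k)}p_i(\zeta',\xi)\leq n^{1/10}p_i(\zeta',\xi)\qquad\text{for all }\zeta,\zeta',\xi.
\end{align*}
In particular, each $p_i$ shrinks the oscillation of a function by at least the factor $1-n^{-1/10}$.

Fix $\xi$ and put $\varphi=p_t(\cdot,\xi)$. Its oscillation is at most $n^{1/10}\min\varphi$. The function $p_1\cdots p_{t-1}\varphi$ is therefore at least $\min\varphi$ and has oscillation at most
\begin{align*}
n^{1/10}(1-n^{-1/10})^{t-1}\min\varphi\leq\tfrac1n\min\varphi .
\end{align*}
This proves the claim for the pair $(\Gamma_0,\Gamma_t)$. By the Markov property, the density for the two sides of the strip is an average of the density for this pair.
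\end{proof}

\begin{proof}[Proof of Theorem~\ref{infinite}]
i) Every Gibbs measure $\nu$ is Gibbs in all the sets $A^k$. So $\Norm{\nu-\pi}{A}\leq1/n$ for every rectangle $A$ and all large $n$.

ii) We follow the recursion of Cesi \cite{Cesi}. Let $c(n)$ be the best constant in \eqref{AT} for all rectangles with sides at most $n$ and all boundary conditions. For each $n$ it is bounded in terms of $n$ and $J$.

Let $n$ be large and let $Q$ have sides at most $n$ and width greater than $3n/4$. Between the columns number $n/4$ and $3n/4$ there are $t=\lfloor n^{1/4}\rfloor$ disjoint strips of width $\lceil n^{2/3}\rceil$. For one such strip, let $Q_1$ be its union with the part of $Q$ to its left, and $Q_2$ its union with the part to its right. Both have width at most $3n/4$. Proposition~\ref{cut} and Lemma~\ref{twoblock} in the appendix give
\begin{align*}
\Big(1-\frac2n\Big)\Ent_{\pi_Q^\eta}f\leq\pi_Q^\eta\big(\Ent_{Q_1}f+\Ent_{Q_2}f\big),
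\end{align*}
where $\Ent_{Q_i}$ is the entropy conditioned on the spins outside $Q_i$. If we now tensorize in $Q_1$ and $Q_2$, the sites of the strip are counted twice and all other sites once. Averaging over the $t$ strips therefore costs the factor $1+1/t$. We do the same for the height and find
\begin{align*}
c(n)\leq\Big(\frac{1+1/t}{1-2/n}\Big)^2c(\lfloor3n/4\rfloor)\leq(1+Cn^{-1/4})\,c(\lfloor3n/4\rfloor).
\end{align*}
The resulting product converges, so $c$ is bounded.

iii) By ii), the measure $\pi_Q^\eta$ has a gap that is uniform in $Q$ and $\eta$. We regard it as the Gibbs measure of a lattice potential with trivial spins outside $Q$, so that Lemma~\ref{detect} i) applies to it. Inside $Q$, the density $\varphi$ of $\pi_Q^{\eta'}$ with respect to $\pi_Q^\eta$ is at most $e^{4J}$, and it depends only on the spins in $B_1(y)$. We may assume $k=\operatorname{dist}(y,A)-2\geq0$. For $0\leq g\leq1$ depending only on $A$,
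\begin{align*}
\pi_Q^{\eta'}(g)-\pi_Q^\eta(g)=\pi_Q^\eta\big(g\,(E_{B_{k+1}(y)\cap Q}\,\varphi-1)\big),
\end{align*}
and the lemma shows that this is exponentially small in $k$.
\end{proof}

\subsection{Slow convergence outside the setting of the theorem}\label{limits}

Each structural assumption has a role. The East model has local rates, a product stationary measure and a positive gap \cite{AD}, yet it needs a time of order $N$ to mix. Its rates can vanish, so the lower bound on the rates cannot be dropped. On a regular tree, the plus phase of the Ising model has a gap even at temperatures where it is not the only Gibbs measure \cite{MSW}. So some assumption on the geometry is needed in Theorem~\ref{infinite}.

On $\ZZ^d$ with $d\geq3$, our proof fails twice in Proposition~\ref{average}. The gradient in Step~3 acquires the factor $\tau_j^{d-2}$, and in Step~5 the surface cost $R^{d-1}$ exceeds the gain $R^{d/2}$. Droplet heuristics \cite{HF,BM} suggest that the statement itself is false in high dimensions: the plus phase of the Ising model should have a gap there, although large droplets disappear slowly. We do not prove this.

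We have not optimized the constant $C$. It grows very quickly as $\gamma_0\to0$, so Theorem~\ref{finite} is a statement about the dependence on $N$.

\section{Convergence bounds for quantum Markov processes}\label{quantum}

\subsection{Davies semigroups}

We now let each spin be a quantum system of dimension at most $s$, and we let the terms $h_Z$ in Definition~\ref{planar} be commuting Hermitian operators. Put $\sigma=e^{-H}/\tr e^{-H}$. The Davies generator \cite{Davies} is $\cL=\sum_x\cL_x$ with
\begin{align*}
\cL_x(\rho)=\sum_{A,\omega}\chi(\omega)\Big(A(\omega)\rho A(\omega)^*-\tfrac12\{A(\omega)^*A(\omega),\rho\}\Big).
\end{align*}
Here $A$ runs through a fixed Hermitian basis of the operators at $x$, which for qubits is the Pauli basis. The operator $A(\omega)$ is the part of $A$ that lowers the energy by $\omega$. The fixed function $\chi$ is continuous and positive, and it satisfies $\chi(-\omega)=e^{-\omega}\chi(\omega)$. Since the terms of $H$ commute, each $A(\omega)$ acts on boundedly many sites, and only boundedly many frequencies from a bounded interval occur. We put $\cT^t=e^{t\cL}$.

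The adjoint $\cL^*$ is self-adjoint for the norm $\Norm{X}{\sigma}^2=\tr(\sigma X^*X)$. Its Dirichlet form is $\cE(X)=\frac12\sum\chi(\omega)\Norm{[A(\omega),X]}{\sigma}^2$, and it satisfies
\begin{align}
C^{-1}\cE(X)\leq\sum_{x,A}\Norm{[A,X]}{\sigma}^2\leq C\,\cE(X).\label{compare}
\end{align}
The second inequality follows from $A=\sum_\omega A(\omega)$. For the first, expand $A(\omega)$ into products of single-site operators and use the Leibniz rule. The factors can be removed because $\Norm{YB}{\sigma}\leq C\Norm{B}{\infty}\Norm{Y}{\sigma}$ for local $B$, which holds since $\sigma^{-1/2}B\sigma^{1/2}$ involves only boundedly many terms of $H$.

Gaps of Davies generators were related to clustering in \cite{KB}. For commuting Hamiltonians, a gap is known to imply rapid mixing in one dimension \cite{KACR}. In two dimensions, rapid mixing is known at high temperature for two-body Hamiltonians \cite{KACR}, and for classes of code Hamiltonians that satisfy a mixing condition \cite{CSS}. Theorem~\ref{finite} gives it from the gap alone.

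\begin{theorem}\label{davies}
Let $H$ be a commuting planar Hamiltonian whose Davies generator has a gap $\gamma\geq\gamma_0$. Below, $C$ depends only on $s,J,q,\chi,\gamma_0$ and, in ii), on the list of terms.\\
i) If the spins are qubits and the terms of $H$ are real multiples of distinct commuting Pauli strings, then
\begin{align*}
\Norm{\cT^t-\cT_\infty}{\diamond}\leq(CN)^Ce^{-\gamma t}.
\end{align*}
ii) If every term acts on two sites and is taken from a fixed finite list, then the relative entropy satisfies $D(\cT^t\rho\|\sigma)\leq e^{-t/C}D(\rho\|\sigma)$ for all states $\rho$. In particular, $\Norm{\cT^t\rho-\sigma}{1}\leq C\sqrt N\,e^{-t/2C}$.
\end{theorem}

Part i) allows arbitrary relations among the Pauli strings and arbitrary bounded couplings. It requires neither translation invariance nor a CSS structure.

\subsection{Stabilizer Hamiltonians}

We use the block decomposition of \cite{AFH,Temme} and compare the blocks with a classical dynamics of Pauli errors.

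\begin{proof}[Proof of Theorem~\ref{davies} i)]
Let $\cP$ be the group of the $4^N$ Pauli strings modulo phases, let $\cS$ be the subgroup generated by the terms of $H$, and let $\cS^\perp$ consist of the strings that commute with these terms. Write $PQP=\varepsilon_Q(P)Q$. Let $\Sigma$ be the set of joint eigenspaces of the terms. The group $\cP$ acts transitively on $\Sigma$, so these spaces have equal dimensions. We identify functions $f$ on $\Sigma$ with operators.

Choose one string $Q$ in each coset of $\cS$. Every operator is uniquely of the form $X=\sum_QQf_Q$. The summands are the components of $X$ under conjugation by $\cS^\perp$, which acts on the block of $Q$ by the character $\varepsilon_Q$. Different cosets have different characters. So the blocks are orthogonal, and each block projection is an average of signed unitary conjugations. These conjugations commute with $\cL^*$. Hence $\cL^*(Qf)=Q\,L_Qf$ for some operator $L_Q$.

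Fix $\varsigma\in\Sigma$, and let $\pi(P)\propto e^{-H(P\varsigma)}$ on $\cP$. This is a classical planar spin system with four values per site. The image of $\pi$ under $P\mapsto P\varsigma$ is the distribution $\pi_\Sigma$ that $\sigma$ induces on $\Sigma$. Define a linear map by
\begin{align*}
V(Qf)(P)=\varepsilon_Q(P)\,f(P\varsigma).
\end{align*}
It satisfies $V(AXA)(P)=V(X)(AP)$ for every Pauli string $A$. It is isometric on each block, from $\Norm{\cdot}{\sigma}$ to $\ell^2(\pi)$. The images of different blocks are orthogonal, because $\pi$ is invariant under $\cS^\perp$ and the characters differ. By counting dimensions, $V$ is unitary.

Now $\Norm{[A,X]}{\sigma}=\Norm{X-AXA}{\sigma}=\Norm{VX-VX(A\,\cdot)}{2}$. By \eqref{compare}, the form $\cE(X)$ is therefore comparable to the heat-bath Dirichlet form of $VX$. By the min-max principle, the ordered eigenvalues of the two generators are comparable. In particular $\gamma\leq C$, and the classical chain has a gap. Theorem~\ref{finite} gives \eqref{LSI} for $\pi$, and Lemma~\ref{nash} then gives $\tr e^{t_1\cL}\leq e$ for some $t_1\leq C\log(CN)$. Consequently
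\begin{align}
\tr e^{t\cL}-1\leq e\,e^{-\gamma(t-t_1)}\qquad\text{for }t\geq t_1.\label{trace}
\end{align}

Each $L_Q$ is self-adjoint on $\ell^2(\pi_\Sigma)$. Its semigroup is contractive on $\ell^\infty$, since $e^{t\cL^*}$ contracts the operator norm, and hence also on $\ell^1$. Moreover,
\begin{align*}
\Ent_{\pi_\Sigma}(|f|^2)=\Ent_\pi\big(|V(Qf)|^2\big)\leq C\,\cE(Qf)=C\langle f,-L_Qf\rangle .
\end{align*}
So Lemma~\ref{nash} gives $\Norm{e^{t_*L_Q}}{2\to\infty}\leq\sqrt e$ for all $Q$, with $t_*\leq C\log(CN)$.

Let $\lambda_Q$ be the smallest nonzero eigenvalue of $-L_Q$, or $\infty$ if there is none. Let $\Pi_Q$ be the projection onto its kernel, which vanishes except in the trivial block. A map into a commutative $C^*$-algebra has completely bounded norm equal to its norm. Hence, for $t\geq t_*+t_1$,
\begin{align*}
\Norm{\cT^t-\cT_\infty}{\diamond}\leq\sum_Q\Norm{e^{tL_Q}-\Pi_Q}{\infty\to\infty}\leq\sqrt e\sum_Qe^{-\lambda_Q(t-t_*)}\leq\sqrt e\,\big(\tr e^{(t-t_*)\cL}-1\big).
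\end{align*}
The claim follows from \eqref{trace}, and for smaller $t$ from the trivial bound $2$.
\end{proof}

\subsection{Two-body Hamiltonians}

We use two published results. The first is the decomposition of Bravyi and Vyalyi \cite{BV}. For commuting terms $h_e$ on the edges of a simple graph, each site splits as
\begin{align*}
\cH_x=\bigoplus_{\alpha_x}\Big(\cH_{x,0}^{\alpha_x}\otimes\bigotimes_{e\ni x}\cH_{x,e}^{\alpha_x}\Big).
\end{align*}
The term $h_e$ with $e=\{x,y\}$ preserves the labels $\alpha$ and acts only on the \emph{edge factor} $\cH_{x,e}^{\alpha_x}\otimes\cH_{y,e}^{\alpha_y}$.

The second is a theorem of Gao and Rouz\'e \cite{GR}. Let a finite-dimensional quantum Markov semigroup be self-adjoint for a norm $\Norm{\cdot}{\sigma}$ with $\sigma$ of full rank. Then the relative entropy between $\rho_t$ and $\rho_\infty=\lim_t\rho_t$ decays exponentially, at a rate that does not depend on an idle reference system.

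\begin{proof}[Proof of Theorem~\ref{davies} ii)]
The decomposition gives $\sigma=\bigoplus_\alpha\pi(\alpha)\sigma^\alpha$. Here $\sigma^\alpha$ is the product of the Gibbs states of the edge factors and the maximally mixed states of the factors $\cH_{x,0}^{\alpha_x}$, and
\begin{align*}
\pi(\alpha)\propto\prod_x\dim\cH_{x,0}^{\alpha_x}\prod_e\tr e^{-h_e^\alpha}.
\end{align*}
So $\pi$ is a classical planar spin system with bounded parameters. For a function $f$ of the labels and an operator $A$ at $x$, we have
\begin{align*}
\Norm{[A,f]}{\sigma}=\Norm{[A,f-E_xf]}{\sigma}\leq C\Norm{f-E_xf}{2}.
\end{align*}
By \eqref{compare}, the heat-bath dynamics of $\pi$ thus has a gap of at least $\gamma_0/C$. Theorem~\ref{finite} gives \eqref{AT} for $\pi$.

Let $\cG_x$ be the channel that measures $\alpha_x$ and resets $\cH_{x,0}^{\alpha_x}$ to the maximally mixed state. Let $\cG_e$ measure the two labels of $e$ and reset the edge factor to its Gibbs state. These channels $\cG_i$ commute and fix $\sigma$. They are adjoints of conditional expectations, so they obey the chain rule
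\begin{align*}
D(\rho\|\tau)=D(\rho\|\cG_i\rho)+D(\cG_i\rho\|\tau)\qquad\text{whenever }\cG_i\tau=\tau.
\end{align*}
Let $\rho$ have full rank and label distribution $p$. The product of all $\cG_i$ maps $\rho$ to $\bigoplus_\alpha p(\alpha)\sigma^\alpha$. The chain rule, data processing and \eqref{AT} give
\begin{align}
D(\rho\|\sigma)\leq\sum_iD(\rho\|\cG_i\rho)+D(p\|\pi)\leq\sum_iD(\rho\|\cG_i\rho)+C\sum_xD(p\|pE_x),\label{split}
\end{align}
where $pE_x$ is $p$ with the label at $x$ resampled.

Fix $x$, let $B$ consist of $x$ and its neighbors, and put $\cL_B=\sum_{y\in B}\cL_y$ and $\tau_x=\lim_te^{t\cL_B}\rho$. By detailed balance, $\tau_x=\sigma^{1/2}X\sigma^{1/2}$, where $X\geq0$ lies in the commutant of the operators $A(\omega)$ that belong to the sites of $B$. This commutant is invariant under conjugation by powers of $\sigma$, and its elements act trivially on $B$. Hence $\tau_x=Y\sigma Y^*$, where $Y=\sigma^{1/2}X^{1/2}\sigma^{-1/2}$ is supported outside $B$.

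It follows that $\tau_x$ is fixed by $\cG_x$ and by $\cG_e$ for $e\ni x$, since these act inside $B$. Furthermore, given the other labels in $B$, the state that $\sigma$ induces outside $B$ does not depend on $\alpha_x$. So the label distribution of $\tau_x$ is Gibbs in $\{x\}$. By the chain rule and data processing, $D(\rho\|\tau_x)$ therefore bounds each term in \eqref{split} that belongs to $x$ or to an edge at $x$. Thus
\begin{align*}
D(\rho\|\sigma)\leq C\sum_xD(\rho\|\tau_x).
\end{align*}

The generator $\cL_B$ acts on boundedly many sites, and only finitely many different such generators occur. Put $\rho_t=e^{t\cL_B}\rho$. The chain rule gives $D(\rho_t\|\sigma)=D(\rho_t\|\tau_x)+D(\tau_x\|\sigma)$. So the theorem of Gao and Rouz\'e yields
\begin{align*}
D(\rho\|\tau_x)\leq-C\,\frac{d}{dt}\Big|_{t=0}D(\rho_t\|\sigma)=C\sum_{y\in B}\Big(-\tr\big[\cL_y(\rho)(\log\rho-\log\sigma)\big]\Big).
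\end{align*}
The terms on the right are nonnegative, and each $y$ occurs for boundedly many $x$. Summing over $x$ gives $D(\rho\|\sigma)\leq-C\frac{d}{dt}\big|_{t=0}D(\cT^t\rho\|\sigma)$. This proves the exponential decay, which extends to all states by continuity. The last claim follows from Pinsker's inequality and $D(\rho\|\sigma)\leq CN$.
\end{proof}

\section{Conclusions}

For general Markov chains, the spectrum cannot certify fast convergence \cite{SRW}. For thermal dynamics in the plane, we have shown that the second eigenvalue already certifies convergence in the optimal time $O(\log N)$. It also implies uniqueness of the Gibbs measure, and it gives a logarithmic Sobolev inequality in all rectangles with all boundary conditions. The result is complete for discrete classical spins with bounded interactions of finite range.

In the quantum case we have treated two classes of commuting Hamiltonians. We have not proved the statement for general commuting Hamiltonians or for noncommuting ones, where the boundary of a region carries quantum information and Proposition~\ref{cut} has no direct analogue. It also remains open how the constant in the logarithmic Sobolev inequality really depends on the gap.

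\appendix

\section{Entropy and two almost independent blocks}

The following lemma is due to Cesi \cite{Cesi}. We include the short proof from \cite{CLP}.

\begin{lemma}\label{twoblock}
Let $Y_1$ and $Y_2$ be random variables on a finite probability space. Suppose that their joint law has a density $h$ with $|h-1|\leq\epsilon$ with respect to the product of their laws. Then every $f\geq0$ satisfies
\begin{align*}
(1-2\epsilon)\Ent f\leq\mathbb E\Ent(f\,|Y_1)+\mathbb E\Ent(f\,|Y_2).
\end{align*}
\end{lemma}
\begin{proof}
Assume $\mathbb Ef=1$ and put $f_i=\mathbb E(f\,|Y_i)$. Jensen's inequality gives
\begin{align*}
\Ent f_1+\Ent f_2=\mathbb E[f\log(f_1f_2)]\leq\Ent f+\log\mathbb E[f_1f_2].
\end{align*}
The difference $\mathbb E[f_1f_2]-1$ is the expectation of $(f_1-1)(f_2-1)(h-1)$ under the product law. By Pinsker's inequality, it is at most $\epsilon\Norm{f_1-1}{1}\Norm{f_2-1}{1}\leq2\epsilon\Ent f$. Hence $\Ent f_1+\Ent f_2\leq(1+2\epsilon)\Ent f$. The claim follows from $\mathbb E\Ent(f\,|Y_i)=\Ent f-\Ent f_i$.
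\end{proof}

\end{document}
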